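\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\mathrm e}
\newcommand{\imm}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lap}{\mathcal L}
\newcommand{\K}{\mathcal K}
\newcommand{\jt}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\title[The nonlinear Landau law]{The exact decay law of nonlinear Landau damping: a universal anomalous exponent for the Vlasov-Poisson and Vlasov-HMF equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
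\begin{abstract}
We determine the large-time behavior of the field generated by a small
monochromatic wave of fixed amplitude, for the periodic nonlinear Vlasov-Poisson
and Vlasov-HMF equations. The field does not follow Landau's exponential law. It
behaves like $t^{-\beta}\e^{-\gamma t}\cos(\omega t+\phi)$, where
$\beta=3.23\ldots$ solves $\sqrt\pi\,\Gamma(3-\beta)=2\Gamma(5/2-\beta)$ and is
independent of the amplitude, the equilibrium and the interaction. For the cosine
perturbation of the Maxwellian, the result covers the whole stable range in the
attractive case, and all sufficiently long or sufficiently short waves in a plasma.
\end{abstract}
\maketitle

\section{Introduction}
For $x\in S^1=\R/2\pi\mathbb Z$ and $v\in\R$, consider the Vlasov equation
\begin{equation}\label{V}
\partial_tf+v\partial_xf+\mathcal F[f]\,\partial_vf=0,
\end{equation}
with the self-consistent force
\begin{equation}\label{force}
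\mathcal F[f](t,x)=-\sum_{k\ne0}\imm k\,w_k\,\zeta_k(t)\e^{\imm kx},\qquad
\zeta_k(t)=\frac1{2\pi}\int_{S^1\times\R}\e^{-\imm kx}f\,dx\,dv .
\end{equation}
The numbers $w_k=w_{-k}$ are real and $|w_k|\le Ck^{-2}$. The Vlasov-Poisson
equation corresponds to $w_k=w/k^2$: it describes a plasma whose period is
$2\pi\sqrt w$ Debye lengths if $w>0$, and a gravitating gas if $w<0$. In the HMF
model $w_{\pm1}=w$ and the other coefficients vanish. The standard datum for the
study of Landau damping is
\begin{equation}\label{cos}
f(0,x,v)=M(v)(1+2\eps\cos x),\qquad M(v)=(2\pi)^{-1/2}\e^{-v^2/2}.
\end{equation}

For the linearized equation, Landau \cite{L} found that the field is asymptotic
to $\Re(C\e^{p_0t})\sin x$, where $p_0$ is the least damped root of the
dispersion relation (see \cite{D} for a proof). Exponentially damped solutions of
the nonlinear equation were first constructed from their asymptotic state, in
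\cite{CM} and \cite{HV}. Mouhot and Villani \cite{MV} then solved the Cauchy
problem. Their theorem was simplified and extended in \cite{BMM}, \cite{GNR},
\cite{IPWW}, and the HMF model was treated in Sobolev spaces in \cite{FR}. The
obstruction at low regularity comes from the plasma echoes \cite{B}, \cite{Lu}.
Benedetto, Caglioti and Rossi \cite{BCR} compared the backward and the forward
problem for the HMF model. Their backward estimate gives the field the full
exponential rate allowed by the datum. Their forward estimate loses part of the
rate, and needs algebraic weights in time to control the echoes.

These damping theorems give upper bounds, and leave open whether Landau's law is
the true behavior of a nonlinear solution. The closest rigorous result we know is
due to Bernier and Mehrenberger \cite{BM}, who obtain the asymptotics of the
coefficient of $\eps^2$ in the expansion of the solution. In physics it has been
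known since \cite{O} that trapping acts on the bounce time $\eps^{-1/2}$. Landau's
law is usually expected to survive when the wave is damped well before that time
(see \cite{BCP} for the threshold between the two regimes).

We show that it does not survive, and we find the law which replaces it. For the
datum \eqref{cos} and every fixed small $\eps>0$, as $t\to+\infty$,
\begin{equation}\label{law}
\mathcal F[f](t,x)=t^{-\beta}\Big(\Re\big(C_\eps\e^{P_\eps t}\big)\sin x
+O\big(t^{-\delta}\e^{t\Re P_\eps}\big)\Big),
\end{equation}
where $C_\eps\neq0$, $\delta>0$, $P_\eps\to p_0$ as $\eps\to0$, and
$\beta=3.23\ldots$ is the unique root in $(3,7/2)$ of
\begin{equation}\label{beta}
\sqrt\pi\;\Gamma(3-\beta)=2\,\Gamma(5/2-\beta).
\end{equation}
We prove this for both equations, for all $-1<w<0$ and for all $w>0$ which are
large enough or small enough (Theorem \ref{maxw}). It follows from a theorem for
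general analytic equilibria and interactions (Theorem \ref{MAIN}), in which the
exponent is always the same. The general theorem has a hypothesis on the phase of
the linear wave, which we have not verified for \eqref{cos} at intermediate $w>0$.

The mechanism is an echo which acts at all times. The initial wave leaves a
permanent trace of size $\eps$ on the mode $-1$ of the distribution. Two actions
of the field, at times $s$ and $t-s$, turn this trace into a field at time $t$.
Since $\e^{p_0s}\e^{p_0(t-s)}=\e^{p_0t}$, the damping does not make this echo
small compared with the wave. On the bounce time scale, the envelope of the wave
then follows the equation
\begin{equation}\label{model}
a'(t)=J[a](t),\qquad a(0)=1,\qquad
J[U](t)=\int_0^{t/2}s^2\,U(s)\,U(t-s)\,ds .
\end{equation}
This is a quadratic relative of the cubic delay equations derived formally for
weakly unstable waves in \cite{H}, \cite{BBP}. The exponent $\beta$ is not fixed
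by the scaling of \eqref{model}, as also happens for some coagulation equations
\cite{EF}.

In Section 2 we find the asymptotic behavior of the solution of \eqref{model}.
The proof uses a finite computation, given in the Appendix. In Section 3 we show
that this behavior is stable. In Section 4 we sum all the echoes of the Vlasov
equation, with no loss in the exponential rate, and prove the main theorem. In
Section 5 we apply it to the Maxwellian and compare it with the linear theory.

\section{The limit problem}
The solution $a$ of \eqref{model} is an entire function of $t^4$ with positive
Taylor coefficients (see the Appendix). We set
\[
p=\frac{a'}a,\qquad Q=t^2p',\qquad W_t(s)=\frac{s^2a(s)a(t-s)}{a(t)},\qquad
\Delta_t(s)=p(t)-p(t-s),
\]
and we want to prove that $Q(t)\to\beta$. Equation \eqref{model} and its
derivative read
\begin{equation}\label{A0}
p(t)=\int_0^{t/2}W_t\,ds,\qquad
p'(t)+\int_0^{t/2}W_t\Delta_t\,ds=\tfrac12W_t(t/2).
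\end{equation}
We write the second identity in scale invariant form. For a function $X$ on
$(0,1]$ and $0<x\le1/2$, with $y_*=\min(y,1-y)$, let
\[
d_X(x)=\int_{1-x}^1X\frac{dy}{y^2},\quad
\rho_X(x)=4x^2\exp\int_x^{1-x}(y_*-x)X\frac{dy}{y^2},\quad
\Phi[X]=\int_0^{1/2}\rho_Xd_X\,dx.
\]
For $X=Q(t\,\cdot)$ we have $d_X(x)=t\Delta_t(tx)$ and
$\rho_X(x)=W_t(tx)/W_t(t/2)$. Hence
\begin{equation}\label{A}
\Phi[Q(t\,\cdot)]+m_tQ(t)=\frac12,\qquad m_t=\frac1{t^2W_t(t/2)},\qquad
\frac{t\,\partial_tm_t}{m_t}=t\Delta_t(t/2)-4 .
\end{equation}
For a constant $X\equiv b<4$,
\begin{equation}\label{Phib}
\Phi[b]=b\,4^{1-b}\int_0^1z^{3-b}(1+z)^{2b-4}dz
=\frac12+\frac{3-b}{2(b-1)}
\Big(\frac{\sqrt\pi\,\Gamma(3-b)}{2\Gamma(5/2-b)}-1\Big).
\end{equation}
The first formula comes from $z=x/(1-x)$. For the second, integrate
$(x\rho_b)'=(3-b+d_b)\rho_b$, evaluate
$\int_0^{1/2}\rho_b=\frac12\int_0^1(1-u)^2(1-u^2)^{-b}du$ for $b<1$, and continue
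analytically in $b$. The function $\Phi[b]$ is increasing on $(0,4)$, with
$\Phi[3]=7/16$ and $\Phi[7/2]=3/5$. Thus $\Phi[\beta]=1/2$ has a unique root
$\beta\in(3,7/2)$, which is the number in \eqref{beta}. We write
\[
\alpha=\beta-3\in(0,1/2).
\]

\subsection{Estimates for $Q$}
The differential of $\Phi$ is $\Phi'[X]V=\int_0^1k_XV\,dy/y^2$, with
\[
k_X(y)=\mathbf 1_{y>1/2}\int_{1-y}^{1/2}\rho_X\,dx
+\int_0^{y_*}(y_*-x)\rho_Xd_X\,dx .
\]
Let $\Theta_X=yk_X'-k_X$, so that $(k_X/y)'=\Theta_X/y^2$. We apply $t\partial_t$
to \eqref{A} and integrate by parts in $y$. This gives
\begin{equation}\label{C}
tQ'(t)=Q(t)(4-Q(t))+\int_0^t\Xi_t(s)\,\big(Q(s)-Q(t)\big)\frac{ds}{s^2},
\end{equation}
where
$\Xi_t(ty)=\frac t{m_t}\big(\Theta_{Q(t\cdot)}(y)-m_tQ(t)\mathbf 1_{y>1/2}\big)$.
Explicitly, for $0\le r\le t/2$,
\begin{align}
t^{-2}\Xi_t(r)&=\int_0^rsW_t\Delta_t\,ds,\label{X1}\\
t^{-2}\Xi_t(t-r)&=(t-r)W_t(r)-p(t)-\frac{Q(t)}t
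+\int_0^rW_t\big(1-(t-s)\Delta_t\big)ds\label{X2}\\
&=\int_0^rsW_t\Delta_t\,ds+\int_r^{t/2}W_t
\Big[s\Delta_t+(t-s)\Big(p(t)-p(s)-\frac2s\Big)\Big]ds.\label{X3}
\end{align}
The last two expressions have the same derivative in $r$, and they agree at
$r=t/2$ by \eqref{A0}. If $Q\ge8/3$ on $[s,t]$, the square bracket in \eqref{X3}
is at least
\begin{equation}\label{pos}
\frac{\frac83\big(s^2-s(t-s)+(t-s)^2\big)-2(t-s)^2}{s(t-s)}\ \ge0 .
\end{equation}
So \eqref{C} almost has a maximum principle once $Q$ exceeds $8/3$. The initial
interval is handled by the following lemma, proved in the Appendix.

\begin{lemma}\label{initial}
We have $0<Q<4$ on $(0,10]$ and $Q>8/3$ on $[2.6,10]$. On $(0,2.6]$ we have
$Q\ge t^4/18$ and $1+t^4/96\le a\le1+t^4/90$. Moreover $1.41\le p(10)\le1.42$,
$a(5)\ge12.5$ and $p(5)\le1.12$.
\end{lemma}

\begin{Proposition}\label{trap}
For all $t\ge2.6$ we have $8/3<Q(t)<4$. For $t\ge10$, the negative part $\Xi_t^-$
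is supported in $[t-2.6,t]$, and $\int\Xi_t^-\,ds/s^2\le0.81$.
\end{Proposition}

\begin{proof}
Let $t\ge10$ be such that $8/3\le Q\le4$ on $[2.6,t]$. We prove the claims on
$\Xi_t$, and we show that $Q$ cannot reach either bound for the first time at $t$.

On $(0,t]$ the function $p$ increases and $p(s)+4/s$ does not. In particular
$p(t)+4/t\le1.82$, and $p(s)\ge1.81-4/s$ for $s\le10$. For $r\le2.6$ it follows
that
\[
\int_{t-r}^t\Big(p-\frac1s\Big)ds\ge\int_{10-r}^{10}\Big(1.81-\frac5s\Big)ds
\ge1.23\,r .
\]
In the other direction, $p(s)-1/s\le p(t)-1/t\le 1.82-5/t$, and more precisely
$p(s)+1/s\le p(t)+1/t\le1.82-3/t$ for $s\in[t-r,t]$, because $Q\ge1$ there. Since
$t\e^{3r/t}\ge10\e^{0.3r}$, we obtain
\begin{equation}\label{Wb}
\frac t{t-r}W_t(r)\le r^2a(r)\e^{-1.23r},\qquad
(t-r)W_t(r)\ge n(r):=10r^2\Big(1+\frac{r^4}{96}\Big)\e^{-1.52r}.
\end{equation}
By \eqref{X1}, \eqref{X3} and \eqref{pos}, $\Xi_t\ge0$ on $[0,t-2.6]$. For
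$r\le2.6$ the integral in \eqref{X2} is at least $-0.01$, because
$(t-s)\Delta_t(s)\le4s/t$. Hence $t^{-2}\Xi_t(t-r)\ge n(r)-1.83$. On $[0.8,2.6]$
the function $n$ first increases and then decreases, and it exceeds $1.9$ at both
ends. Therefore
\[
\int\Xi_t^-\frac{ds}{s^2}\le\int_0^{0.8}\frac{(1.83-n(r))_+}{(1-r/10)^2}\,dr
<0.81 .
\]
(The value of the integral is about $0.798$.) So $\Xi_t^-$ contributes at most
$\frac43\cdot0.81=1.08$ to \eqref{C}, in absolute value.

Suppose that $Q(t)=8/3$. The only other negative contribution to \eqref{C} comes
from $[0,2.6]$. We use \eqref{X1}, \eqref{Wb}, the bound
$t^2\Delta_t(s)\le4st/(t-s)$ and Lemma \ref{initial}. The size of this
contribution is at most
\[
4\int_0^{2.6}s^4\Big(1+\frac{s^4}{90}\Big)\e^{-1.23s}
\int_s^{2.6}\Big(\frac8{3y^2}-\frac{y^2}{18}\Big)dy\,ds<4\cdot0.59 .
\]
(This is the integral of a polynomial times an exponential, with value about
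$0.583$.) Thus $tQ'(t)\ge32/9-1.08-2.36>0$, which is impossible at a first
contact.

Suppose that $Q(t)=4$, and let $c=p(5)+4/5$, so that $p(t)\le c\le1.92$. For
$s\le5$ we have $W_t(s)\ge s^2a(s)\e^{-cs}$ and $t^2\Delta_t(s)\ge8s/3$. Hence
\[
\int_0^5\Xi_t(4-Q)\frac{ds}{s^2}\ge\frac83\int_0^5s^4a\,\e^{-cs}
\Big(\frac4s+p-c\Big)ds=\frac83\,5^4a(5)\e^{-5c}>1.4 .
\]
Thus $tQ'(t)\le1.08-1.4<0$, which is again impossible.
\end{proof}

\subsection{The anomalous exponent}
\begin{Theorem}\label{limit}
There exist $\Lambda\in(1.6,1.82]$ and $C_*,\delta_0>0$ such that, as
$t\to+\infty$,
\[
p(t)=\Lambda-\frac\beta t+O(t^{-1-\delta_0}),\qquad
a(t)=C_*t^{-\beta}\e^{\Lambda t}\big(1+O(t^{-\delta_0})\big).
\]
\end{Theorem}

\begin{proof}
It suffices to show that $Q=\beta+O(t^{-\delta_0})$. The bounds on $\Lambda$ then
follow from those on $p(10)$ and $Q$.

We first show that $g_t:=\int_{1/2}^1(4-Q(ty))\,dy/y^2=4-t\Delta_t(t/2)$ is
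bounded below by a positive constant. This is clear for bounded $t$. We have
$\int_0^{1/2}\rho_2\frac{4x}{1-x}dx=2\Phi[2]=\frac12$ and $\rho_{8/3}>\rho_2$ on
$(0,1/2)$. So there is $x_0>0$ with
$\int_{x_0}^{1/2}\rho_{8/3}\frac{4x}{1-x}dx>\frac12$. For $t\ge2.6/x_0$,
\eqref{A} gives
\[
\frac12\ge\Phi[Q(t\,\cdot)]\ge
\int_{x_0}^{1/2}\rho_{8/3}\Big(\frac{4x}{1-x}-g_t\Big)dx,
\]
which proves the claim.

Consequently there is $c\in(0,1/2)$ such that $m_t\le Ct^{-c}$ for $t\ge1$.
Summing over dyadic intervals, we also get $\rho_X(x)\le Cx^{c-2}$ for every
convex combination $X$ of $Q(t\,\cdot)$ and $\beta$. Let $\bar k$ be the average
of $k_X$ over these combinations, and let $\Theta^+(y)=m_t\Xi_t^+(ty)/t$. Then
\begin{equation}\label{kb}
0\le\bar k\le Cy^{1+c}(1-y)^{c-1},\qquad\Theta^+\le Cy^{1+c}(1-y)^{c-2}.
\end{equation}
For large $t$ we also have $\rho_X\ge4x^2$ and $d_X\ge8x/3$. Hence
$\int\bar k\,dy/y^2\ge c_1>0$. Moreover, by \eqref{X1}, \eqref{X3} and
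\eqref{pos}, $\Theta^+\ge c_\varrho>0$ on $[\varrho,1-\varrho]$ for each fixed
$\varrho>0$ and large $t$.

Let $\delta_0\le c/2$ and suppose that $t^{\delta_0}|Q(t)-\beta|$ is unbounded.
Then there are arbitrarily large times $t$ at which this function exceeds $1$ and
equals its maximum over $(0,t]$. At such a time,
$V(y)=(Q(ty)-\beta)/(Q(t)-\beta)$ satisfies
\[
|V(y)|\le y^{-\delta_0},\qquad V(1)=1,\qquad V'(1)\ge-\delta_0,
\]
and $m_t/|Q(t)-\beta|=o(1)$. Multiplying \eqref{C} by $m_t/(Q(t)-\beta)$ we get
$\int\Theta^+(1-V)\,dy/y^2\le o(1)$. By \eqref{kb},
$\int\Theta^+(y^{-\delta_0}-V)\,dy/y^2\le C\delta_0+o(1)$. The integrand is now
nonnegative, so
\[
\int_\varrho^{1-\varrho}(y^{-\delta_0}-V)\,dy\le C_\varrho\delta_0+o(1).
\]
On the other hand, \eqref{A} and $\Phi[\beta]=1/2$ give
$\int\bar kV\,dy/y^2=o(1)$. Therefore
\[
c_1\le\int\bar k\,(y^{-\delta_0}-V)\frac{dy}{y^2}+o(1)
\le C\varrho^{c/2}+C'_\varrho\delta_0+o(1).
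\]
This is a contradiction if we choose first $\varrho$ and then $\delta_0$ small.
\end{proof}

\section{Stability of the limit solution}
We may assume $\delta_0\le\min(\alpha,1/4)$. Let $\jt t=1+t$,
$u(t)=a(t)\e^{-\Lambda t}$ and $\nu(s)=s^2u(s)$. Theorem \ref{limit} gives, for
$t\ge1$ and $0<s\le t/2$,
\begin{equation}\label{nu}
\nu(s)=C_*s^{-1-\alpha}\big(1+O(s^{-\delta_0})\big),\qquad
W_t(s)=\nu(s)\Big(1-\frac st\Big)^{-\beta}\big(1+O(st^{-1-\delta_0})\big).
\end{equation}
Letting $t\to\infty$ in \eqref{A0} we get $\int_0^\infty\nu=\Lambda$.

For $0<\delta<\delta_0$, let $\mathcal Y$ be the space of continuous complex
functions on $[0,\infty)$ with $\|y\|=\sup\jt t^{\alpha+\delta}|y(t)|<\infty$.
Let $G(t)=\jt t^{\alpha-1}$, and let $\mathcal X$ be the space of functions
\[
\varphi=c_0+\psi,\qquad\psi=c_1G+G*y,\qquad(c_0,c_1,y)\in\C^2\times\mathcal Y,
\]
where $*$ is the convolution on $[0,t]$. This representation is unique, and we
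set $\|\varphi\|=|c_0|+|c_1|+\|y\|$. If $\|\varphi\|\le1$ and $s\le t/2$, then
\begin{equation}\label{psi}
|\psi(t)|\le C\jt t^{-\delta},\qquad|\psi'(t)|\le C\jt t^{-\alpha-\delta},\qquad
|\psi(t)-\psi(t-s)|\le Cs^\alpha\jt t^{-\alpha-\delta}.
\end{equation}
For the last bound, split the convolution at $t/4$ and use
$\int_0^\infty|G(\cdot+s)-G|\le Cs^\alpha$.

\subsection{Estimates for the linearized operator}
We extend all functions by zero to negative times, and we put
$\omega_\varphi=\varphi(t)-\varphi(t-s)-\varphi(s)$ and
\[
\mathcal A\varphi=\varphi'+\int_0^{t/2}W_t\,\omega_\varphi\,ds+\ell(\varphi),
\qquad\ell(\varphi)=\int_0^\infty\nu\varphi\,ds .
\]
To invert $\mathcal A$ we use a classical theorem on Wiener-Hopf operators.

\begin{Theorem}[\cite{K}]\label{krein}
Let $K\in L^1(\R)$, and assume that $\mathfrak m(z)=1+\int_\R K(x)\e^{-zx}dx$ does
not vanish on $\Re z=0$. Then $y\mapsto y+\int_0^\infty K(\cdot-x)y(x)\,dx$ is a
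Fredholm operator on the bounded continuous functions on $[0,\infty)$. If
$\mathfrak m$ extends meromorphically to $\Re z>0$, continuously up to the axis,
and tends to $1$ at infinity, then the index is the number of poles minus the
number of zeros in $\Re z>0$.
\end{Theorem}

\begin{lemma}\label{iso}
For $\delta$ small enough, $\varphi\mapsto(\mathcal A\varphi,\varphi(0))$ is an
isomorphism from $\mathcal X$ onto $\mathcal Y\times\C$.
\end{lemma}

\begin{proof}
If $\mathcal A\varphi=0$ and $\varphi(0)=0$, then $\chi=\varphi+\ell(\varphi)t$
solves the Volterra equation $\chi'+\int_0^{t/2}W_t\,\omega_\chi=0$ with zero
datum. So $\chi=0$, and $\varphi=0$ because it is bounded. It remains to show that
the map is bounded and Fredholm of index zero.

We have $\mathcal A1=\Lambda-p\in\mathcal Y$, and
$\mathcal A\psi=\mathcal D\psi+\mathcal B\psi$ with
\[
\mathcal D\psi=\psi'+\int_0^\infty\nu(s)\big(\psi(t)-\psi(t-s)\big)ds,\qquad
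\mathcal B\psi=\int_0^\infty\big(W_t\mathbf 1_{s<t/2}-\nu\big)\omega_\psi\,ds .
\]
An operator on $\mathcal Y$ is compact if the image of the unit ball is locally
equicontinuous and uniformly $o(t^{-\alpha-\delta})$. We use this criterion three
times.

\emph{The operator $\mathcal D$.} We have $\mathcal D(G*y)=Ey:=y+j*y$, where
$j=\mathcal DG$ for $t>0$. Using \eqref{nu} and the identity
$\int_0^\infty s^{-1-\alpha}(t^{\alpha-1}-(t-s)_+^{\alpha-1})ds=0$ at time $t+1$,
we find $j=O(\jt t^{-1-\delta_0})$. With
$\Lap[j](z)=\int_0^\infty\e^{-zt}j(t)\,dt$,
\[
1+\Lap[j](z)=\Big(z+\int_0^\infty\nu(s)(1-\e^{-zs})\,ds\Big)\Lap[G](z).
\]
For $\Re z\ge0$, $z\ne0$, both factors have positive real part, the second
because $G$ is completely monotone. As $z\to0$ the product tends to
$j_0=C_*\Gamma(\alpha)\Gamma(1-\alpha)/\alpha>0$. Conjugation by the weight
$\jt t^{\alpha+\delta}$ changes $E$ by an integral operator whose kernel has
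$L^1_s$ norm $O(t^{-\delta_0})$, which is compact. By Theorem \ref{krein}, $E$ has
index $0$ on $\mathcal Y$.

\emph{The operator $\mathcal B$.} Let
$b(x)=x^{-1-\alpha}\big((1-x)^{-\beta}\mathbf 1_{x<1/2}-1\big)$ and
\[
\mathcal B_\infty\psi(t)=C_*t^{-\alpha}\int_0^\infty b(x)
\big(\psi(t)-\psi(t-tx)-\psi(tx)\big)dx .
\]
If $|\psi|\le\jt t^{-\delta}$, then \eqref{nu} gives
$\mathcal B\psi=O(\jt t^{-\alpha-\delta})$ and
$(\mathcal B-\mathcal B_\infty)\psi=O(t^{-\alpha-\delta-\delta_0})$. In
particular $\mathcal A$ is bounded. Define
$Ty=j_0^{-1}\mathcal B_\infty\big(t^{\alpha-1}*(y\mathbf 1_{t\ge1})\big)$ for
$t\ge1$, and extend it continuously by a constant on $[0,1]$. Since
$G-t^{\alpha-1}$ is integrable and $O(t^{\alpha-2})$ at infinity, the operator
$y\mapsto\mathcal B(G*y)-j_0Ty$ is compact.

In the variable $\log t$, and after multiplication by $t^{\alpha+\delta}$, $T$ is
a Wiener-Hopf operator with integrable kernel. The functions
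$t^{\alpha+\delta}Ty$, $\|y\|\le1$, are then uniformly equicontinuous in $\log t$,
so $(E-j_0)T$ is compact as well. Thus $y\mapsto\mathcal A(G*y)$ equals $E(I+T)$
up to a compact operator.

\emph{The index.} Testing on $y=t^{z-\alpha}$, $\Re z=-\delta$, we find that the
symbol of $I+T$ is
\[
\mathfrak m(z)=1+\frac{C_*}{j_0}\mathrm B(\alpha,z+1-\alpha)
\int_0^\infty b(x)\,\omega_z(x)\,dx,\qquad\omega_z=1-(1-x)_+^z-x^z,
\]
where $\mathrm B$ is Euler's function. The integral extends meromorphically to
$\Re z\ge-\delta$, with only a simple pole at $\alpha$, and it is bounded at
infinity. So $\mathfrak m\to1$ at infinity. Since
$C_*\mathrm B(\alpha,z+1-\alpha)\int_0^\infty x^{-1-\alpha}(1-(1-x)_+^z)dx=j_0$,
for $\Re z>\alpha$ we have
\[
\mathfrak m(z)=\frac{4^{\beta-1}C_*}{j_0}\,\mathrm B(\alpha,z+1-\alpha)
\int_0^{1/2}\rho_\beta\,\omega_z\,dx .
\]
We compute $\Phi'[\beta]V$ for $V=z(z-1)y^z$ in two ways. The variations of
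$\log\rho$ and of $d$ are $\omega_z(1/2)-\omega_z$ and $z\omega_z-x\omega_z'$. We
integrate by parts, using $(x\rho_\beta)'=(d_\beta-\alpha)\rho_\beta$ and
$\Phi[\beta]=1/2$, and we obtain the left side of
\[
(z-\alpha)\int_0^{1/2}\rho_\beta\,\omega_z\,dx
=(z-1)\int_0^1\Theta_\beta(y)(1-y^z)\frac{dy}{y^2}.
\]
The right side comes from $(k_\beta/y)'=\Theta_\beta/y^2$. The computation
\eqref{X1}--\eqref{pos}, with $m_t=0$, shows that $\Theta_\beta>0$. Also
$\Theta_\beta(y)=O(y^{2-\alpha}(1-y)^{-1-\alpha})$. So the last integral is
analytic for $\Re z>\alpha-1$, has a simple zero at $0$, and has positive real
part elsewhere in $\Re z\ge0$.

For small $\delta$, then, $\mathfrak m$ has in $\Re z\ge-\delta$ exactly the
simple zeros $0,1$ and the simple pole $\alpha$. Hence $I+T$ has index $-1$. The
two parameters $c_0,c_1$ and the one initial condition bring the index to $0$.
\end{proof}

\subsection{The stability result}
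We fix $\delta$ so that Lemma \ref{iso} holds for both $\delta$ and $\delta/2$.
From now on
\[
b=\beta+\alpha+\delta .
\]

\begin{Theorem}\label{stab}
There is $\theta_0>0$ such that, for $|\kappa-1|\le2\theta_0$ and
$r\in\mathcal Y$ with $\|r\|\le\theta_0$, the problem
\begin{equation}\label{pert}
U'+\lambda U=\kappa J[U]+u\,r,\qquad U(0)=1,
\end{equation}
has a solution $(U,\lambda)$ with $\lambda=\Lambda\kappa^{1/4}+O(\|r\|)$,
$\Re\lambda\ge3/2$, and
\begin{equation}\label{U}
\begin{gathered}
U(t)=\jt t^{-\beta}\big(C_U+O(\jt t^{-\delta})\big),\quad0<|C_U|\le C,\qquad
|U'(t)|\le C\jt t^{-b},\\
|U(t)-U(t-s)|\le C\jt s^{\alpha+\delta}\jt t^{-b}\quad\text{for }s\le t/2 .
\end{gathered}
\end{equation}
The solution is real if $\kappa$ and $r$ are real. Moreover $\lambda$, $U$ and
$U'$ depend continuously on $(\kappa,r)$ for locally uniform convergence.
\end{Theorem}

\begin{proof}
Put $\kappa U=u(1+\varphi)$ and $\lambda=\Lambda+\ell(\varphi)$. Then
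\eqref{pert} becomes $\varphi(0)=\kappa-1$ and
\[
\mathcal A\varphi=\kappa r
+\varphi(t)\Big(\int_0^{t/2}W_t\,\varphi(s)\,ds-\ell(\varphi)\Big)
+\int_0^{t/2}W_t\,\big(c_0+\psi(s)\big)\big(\psi(t-s)-\psi(t)\big)ds .
\]
The large parenthesis belongs to $\mathcal Y$ by \eqref{nu}. Since
$\mathcal A\psi$ and $\psi'$ belong to $\mathcal Y$, so does
$\int_0^{t/2}W_t(\psi(t-s)-\psi(t))ds$. The term containing $\psi(s)$ is bounded
by $C\jt t^{-\alpha-\delta}\int\jt s^{-1-\delta}ds$, by \eqref{psi}. So the
nonlinearity is a bounded quadratic map from $\mathcal X$ to $\mathcal Y$.

By Lemma \ref{iso} and the implicit function theorem there is a unique small
solution $\varphi$, analytic in $(\kappa,r)$. The bounds \eqref{U} follow from
\eqref{psi} and Theorem \ref{limit}, with $C_U=C_*(1+c_0)/\kappa$. For $r=0$ and
$\kappa>0$ we have $\e^{\lambda t}U(t)=a(\kappa^{1/4}t)$. Hence
$\lambda=\Lambda\kappa^{1/4}$, and this extends to complex $\kappa$ by
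analyticity. Finally, a bounded sequence in $\mathcal Y$ which converges locally
uniformly converges in the norm with exponent $\delta/2$. The same argument with
that exponent gives the continuity.
\end{proof}

\section{The Cauchy problem}
We now consider \eqref{V} with the datum
\begin{equation}\label{datum}
f(0,x,v)=\eta(v)+2\eps\,g(v)\cos x,
\end{equation}
where $\eta$ and $g$ are real even Schwartz functions. We write
$\tilde g(\xi)=\int\e^{-\imm v\xi}g\,dv$ and
$D_n(p)=1+w_n\Lap[\xi\tilde\eta](p)$. We assume that there are
$0<\gamma_0<\gamma_1<\gamma_2$ such that:
\begin{itemize}
\item[(H1)] $|\tilde\eta(\xi)|+|\tilde g(\xi)|\le C\e^{-\gamma_2|\xi|}$;
\item[(H2)] in $\Re p\ge-\gamma_1$, the functions $D_n$ with $n\ge2$ have no
zeros, and $D_1$ has only a simple real zero $p_0$, or only a pair of simple
zeros $p_0,\bar p_0$, with $\Re p_0=-\gamma_0$;
\item[(H3)] $A:=\Lap[\tilde g](p_0)/D_1'(p_0)$ is not zero, and
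$|\arg A^2|\le\theta_0$.
\end{itemize}
The condition on $\arg A^2$ is automatic when $p_0$ is real. We write the proofs
for non-real $p_0$. If $p_0$ is real, all the unknowns are taken real, and the
symbol $2\Re$ and the terms coming from $\bar p_0$ are omitted.

The small parameter is the bounce frequency
\[
\sigma=|\eps w_1A|^{1/2},\qquad\text{so that }\eps\asymp\sigma^2 .
\]
Constants do not depend on $\sigma$. The symmetry $(x,v)\mapsto(-x,-v)$ makes
$\zeta_{-k}=\zeta_k$ real. The Fourier transform
$\hat h_n(t,\xi)=\frac1{2\pi}\int\e^{-\imm nx-\imm v\xi}h\,dx\,dv$ of
$h(t,x,v)=f(t,x+vt,v)$ satisfies
\begin{equation}\label{h}
\partial_t\hat h_n(t,\xi)=-\sum_{k\ne0}kw_k\zeta_k(t)\,(\xi-nt)\,
\hat h_{n-k}(t,\xi-kt),
\end{equation}
and self-consistency means $\zeta_n(t)=\hat h_n(t,nt)$.

We first regard the $\zeta_k$ as given, and we iterate \eqref{h}. A
\emph{history} consists of $n_0\in\{0,\pm1\}$, $\xi_0\in\R$, and $m\ge0$
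\emph{kicks} $(k_j,s_j)$, with charges $k_j\ne0$ and times $0<s_1<\dots<s_m$. It
ends at $(n,\xi)=(n_0+\sum k_j,\ \xi_0+\sum k_js_j)$, and its weight is
\[
\hat h_{n_0}(0,\xi_0)\prod_{j=1}^m\big(-k_jw_{k_j}\zeta_{k_j}(s_j)L_j\big),\qquad
L_j=\xi_0-n_0s_j-\sum_{i<j}k_i(s_j-s_i).
\]
Then $\hat h_n(t,\xi)$ is the total weight of the histories which end at
$(n,\xi)$ and whose times are at most $t$. Indeed, the forces used below are
analytic in $x$. If the force is multiplied by $z$, the characteristics, and hence
$\hat h_n(t,\xi)$, are analytic in $z$ near $[0,1]$. The sum over histories is
the Taylor series at $z=0$, and our estimates show that it converges for
$|z|\le2$ at the points $(n,\xi)$ where we use it.

Let $N_n(t)$ be the part of $\hat h_n(t,nt)$ which remains after removing the
histories with $m=0$ and those with $m=1$, $n_0=0$. The equations for the field
are
\begin{equation}\label{volt}
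\zeta_n+K_n*\zeta_n=\eps\tilde g\,\delta_{n,1}+N_n,\qquad
K_n(t)=n^2w_n\,t\,\tilde\eta(nt),\qquad n\ge1 .
\end{equation}
We invert the Laplace transform on the line $\Re p=-\gamma_1$, where $D_n-1$ is
square integrable. By (H1) and (H2), the solution of $\zeta+K_n*\zeta=R$ is
\begin{equation}\label{res}
\zeta=R+\Gamma_n*R+\delta_{n,1}\,2\Re\frac{\e^{p_0t}*R}{D_1'(p_0)},\qquad
|\Gamma_n(t)|\le Cn\,\e^{-\gamma_1nt},
\end{equation}
for real $R$. In particular the linearized field is
$\zeta^{\rm lin}=2\Re(\eps A\e^{p_0t})+O(\eps\e^{-\gamma_1t})$.

\subsection{Estimates for the histories}
Let $b_1=\beta$, and $b_k=2+(1+\alpha)k+\delta$ for $k\ge2$. Given
$\gamma\in[3\gamma_0/4,\gamma_0]$ and a small constant $\tau_0>0$, let $E_k(t)$ be
the smaller of
\begin{equation}\label{E}
\sigma^2k^{-2}\e^{-\gamma kt}(1+\sigma t)^{-b_k}\qquad\text{and}\qquad
\sigma^{k+1}k^{-2}\e^{-\gamma_0kt/2}(1+\tau_0t)^{-b_k}.
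\end{equation}
Until the proof of Theorem \ref{MAIN} we assume that
\begin{equation}\label{boot}
|\zeta_1|\le CE_1,\qquad|\zeta_k|\le\sigma^{1/2}E_k\quad\text{for }k\ge2 .
\end{equation}
Both functions in \eqref{E} have the form
$\theta\tau^2\mu^kk^{-2}\e^{-\gamma'kt}(1+\tau t)^{-b_k}$, with
\[
(\gamma',\tau,\mu,\theta)=(\gamma,\sigma,1,1)\qquad\text{or}\qquad
(\gamma_0/2,\tau_0,\sigma,\sigma\tau_0^{-2}).
\]
In both cases $\theta\le C$, $\theta\tau\le C\sigma$ and $\tau\ge\sigma$. We
\emph{normalize} the weight of a history ending at $(n,\xi)$ by multiplying it by
$\e^{\gamma'\xi}\mu^{-n}$. This factor splits among the initial datum and the
kicks.

The \emph{seed} of a history consists of $n_0$, $\xi_0$ and the kicks of negative
charge. It is \emph{trivial} if $n_0=0$ and there are no such kicks. We set
\[
q=\sum_{k_j<0}|k_j|-n_0\ge-1,\qquad y_0=\xi_0-\sum_{k_j<0}|k_j|s_j,\qquad
X=1+|\xi_0|+\sum_{k_j<0}|k_j|s_j .
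\]
The positive kicks have total charge $n+q$.

\begin{lemma}\label{seed}
Consider the histories which end with $n\le0$, or at $(n,nt)$ with times at most
$t$. They satisfy $|L_j|\le2X+q_+s_j$. Moreover there is
$c=c(\gamma_0,\gamma_2)>0$ with the following property. For each fixed $C'$, the
normalized absolute weight of the seeds, with this bound for $L_j$ and multiplied
by $\e^{cX+C'q}$, has total mass $O(1)$ (integrating also in $\xi_0$). The mass is
$O(\sigma)$ for the nontrivial seeds, $O(\sigma^2)$ for the nontrivial seeds with
$q\ge0$, and $O(\sigma^3)$ for the seeds with $q\ge2$.
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{Lj}
L_j=\Big[\xi_0-\sum_{k_i<0}|k_i|\min(s_i,s_j)\Big]+qs_j
-\sum_{k_i>0}k_i(s_j-s_i)_+ ,
\end{equation}
and the bracket is at most $X$ in absolute value. If $n\le0$, the last sum lies in
$[0,qs_j]$. In the other case
\begin{equation}\label{def}
\sum_{k_i>0}k_i(t-s_i)=qt+y_0 .
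\end{equation}
Since $s_j-s_i\le s_j(t-s_i)/t$, the last sum in \eqref{Lj} then lies in
$[0,qs_j+y_0s_j/t]$. This proves the bound on $L_j$, which is uniform in $n$.

A negative kick therefore contributes at most
$C\sigma^{|k|+1}\e^{-\gamma'|k|s}(1+s)(2X+q_+)$. The ordering of $m'$ such kicks
gives a factor $1/m'!$, and $(2X+q_+)^{m'}/m'!\le C^{m'}\e^{cX+q_+}$. If
$2c<\min(\gamma_0/2,\gamma_2-\gamma_0)$, the remaining integrals converge and
factorize. Each negative kick then gives $(C\sigma)^{|k|+1}$. The initial datum
gives $O(\sigma)$ if $n_0=1$ and $O(\sigma^2)$ if $n_0=-1$. We conclude by
summing a geometric series.
\end{proof}

We write $S=1+\tau s$ and $T=1+\tau t$. The normalized factor of a positive kick
is at most
\begin{equation}\label{kick}
C\theta\tau^2k^{-2}S^{-b_k}|L|\,ds\le B\,k^{-2}S^{1-b_k}\,dS,\qquad
B=C\theta(2\tau X+q_+).
\end{equation}
We shall always sum in the following way. We fix the seed, and we use the
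constraint on the final frequency to eliminate the time of the last positive kick.
This replaces its $dS$ by at most $\tau$. We bound each of the other positive
kicks by $Bk^{-2}$ times a measure of bounded mass. If there are $m$ positive
kicks, the sum of $\prod k_j^{-2}$ over their charges is at most $C^m(n+q)^{-2}$.
Since the times are ordered, the sum over $m$ costs a factor $\e^{CB}$. Lemma
\ref{seed} absorbs this factor. It also absorbs $C^q$, any fixed power of
$X+|q|$, and $\e^{2\tau X}$, provided $\tau_0\le c/4$. We write $\lesssim$ for
inequalities which hold up to such factors. We also take
$5\tau_0<\gamma_1-\gamma_0$.

\subsection{Estimates for $\zeta_n$, $n\ge2$}
\begin{Proposition}\label{high}
Assume \eqref{boot}. For $n\ge2$, the function $N_n$ and the solution of
$\zeta+K_n*\zeta=N_n$ are bounded by $C\sigma E_n$, uniformly in $n$.
\end{Proposition}

\begin{proof}
The second bound follows from the first by \eqref{res}, because $b_n\le5n$. For
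each set of parameters, we have to bound the normalized weight by
$C\sigma\theta\tau^2n^{-2}T^{-(1+\alpha)n-2-\delta}$. In this proof ``kick''
means positive kick. By concavity $S\ge T^{s/t}$, and
\begin{equation}\label{chord}
\prod_jT^{-(1+\alpha)k_js_j/t}=T^{-(1+\alpha)(n-y_0/t)}
\le\e^{2\tau X}\,T^{-(1+\alpha)n}.
\end{equation}

\emph{Case $q\le0$.} Here $|L_j|\le2X$. By \eqref{def} all the kicks have
$s\ge t-X$, hence $S\ge T/(2X)$. After using \eqref{chord}, each kick is left with
at most $C\theta\tau^2Xk^{-2}S^{-2}ds$, and with a further $S^{-\delta}$ if
$k\ge2$. If there are at least two kicks, the last two give a factor
$\lesssim(\theta\tau^2)^2T^{-4}$, and $\theta\tau^2\le C\sigma$. If there is only
one kick, the seed is nontrivial and gives $\sigma$. In that case either $q=0$
and $k=n\ge2$, which gives $T^{-2-\delta}$, or $q=-1$, and then $T\le2X$ by
\eqref{def}.

\emph{Case $q\ge1$, $\tau X>T/2$.} We use
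$S^{1-b_k}\le T^{-(1+\alpha)ks/t}\cdot T^{s/t}S^{-2}$. The function
$T^{s/t}S^{-2}$ is at most $1$, and its integral over $1\le S\le T$ is bounded
uniformly in $T$ (split at $S=\sqrt T$ and $S=T/2$). By \eqref{chord} and
$1\le(2\tau X/T)^3$, these histories give at most
$C\sigma^2\theta\tau^4n^{-2}T^{-(1+\alpha)n-3}$.

\emph{Case $q\ge1$, $\tau X\le T/2$.} List the values $S_j$ in decreasing order,
each repeated $k_j$ times. There are $n+q$ entries. We call the first $n$ the top
entries, and we denote the $n$-th by $S_*$. The constraint is
$\sum(S-1)=n(T-1)-\tau y_0$, where the sum is over all the entries. It implies
$(q+1)S_*\ge T/2$ and
\[
\sum_{\rm top}(T-S)=\tau y_0+\sum_{\text{not top}}(S-1)\le(2q+1)S_* .
\]
Since $\log(T/S)\le(T-S)/S_*$ for the top entries, we get
$\prod_{\rm top}(T/S)\le\e^{2q+1}$.

Call a kick \emph{high} if it has a top entry, and \emph{low} otherwise. Up to
$C^q$, the high kicks give $T^{-(1+\alpha)n}$, times $Bk^{-2}dS/T$ for each of
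them. Each low kick gives at most $Bk^{-2}S^{-2-\alpha}dS$. This yields the bound
$C\sigma^2\theta\tau n^{-2}T^{-(1+\alpha)n-1}$. As $\sigma\le\tau$, it remains to
gain a factor $T^{-1-\delta}$.

If the high kicks have total charge greater than $n$, there is an unused factor
$S_*^{-1-\alpha}\lesssim T^{-1-\alpha}$, which is enough. Otherwise
\[
\sum_{\rm high}k(T-S)\le Y_0:=2\tau X+\sum_{\rm low}k(S-1)\lesssim\prod_{\rm low}S .
\]
By \eqref{Lj}, the last kick has $|L|\le n(t-s)+X$, so $\tau|L|\le 2Y_0$. This
improves \eqref{kick} by a factor $\lesssim\min(1,Y_0/T)$. If it is the only high
kick, its charge is $n\ge2$, and we have a further $T^{-\delta}$. If not, the
previous kick has $S\in[T-Y_0,T]$, which gives a second factor $\min(1,Y_0/T)$.
In both cases the gain is $\lesssim T^{-1-\delta}\prod_{\rm low}S^{1+\delta}$. The
measure $S^{-1-\alpha+\delta}dS$ is finite because $\delta<\alpha$.
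\end{proof}

\subsection{Estimates for $\zeta_1$}
From now on we use only the first set of parameters, so $T=1+\sigma t$. Given $U$
and $P$, we write
\[
N^+_{\kappa,\lambda_1}(t)=\eps\sigma A\,D_1'(p_0)\,\e^{Pt}
\big(\kappa J[U]+\lambda_1U\big)(\sigma t).
\]

\begin{Proposition}\label{first}
Assume \eqref{boot} with $\gamma=-\Re P$, where $P=p_0+O(\sigma)$. Assume also
that $|\zeta_1-\zeta^{\rm lin}|\le C\eps\sigma$ and
\begin{equation}\label{form}
\zeta_1(t)=2\Re\big(\eps A_*\e^{Pt}U(\sigma t)\big)
+O\big(\eps\e^{-\gamma t}(\sigma T^{-b}+\e^{-ct})\big)
\end{equation}
for some $c>0$, where $A_*=A+O(\sigma)$ and $U$ satisfies \eqref{U}. Then
\[
N_1=2\Re N^+_{\kappa',\lambda_1'}+O\big(\sigma^{7/2}\e^{-\gamma t}T^{-b}\big),
\qquad\kappa'=\frac{A^2}{|A|^2}+O(\sigma),\quad\lambda_1'=O(\sigma).
\]
\end{Proposition}

\begin{proof}
\emph{Step 1: the last kick has charge $1$.} Suppose that the last kick is
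negative. Then $q\ge0$, all the times are at most $X$, and $t\le(2+q)X$. The seed
gives $\sigma^2$ and the last positive kick gives a factor $\lesssim\sigma^2$, so
the normalized total is $O(\sigma^4T^{-b})$.

Suppose that the last kick has charge $k\ge2$. Then $q\ge1$ and
$S\ge T/(X+1+q)$. By \eqref{boot} this kick gives a factor
$\lesssim\sigma^{3/2}T^{1-b_2}$, and $b_2-1=b$. The seed again gives $\sigma^2$.

Up to the allowed error, we are left with
\[
\int_0^t\K(t-\xi,\xi)\,\zeta_1(t-\xi)\,d\xi,\qquad
\K(s,\xi)=-w_1\xi\big(\hat h_0(s,\xi)-\tilde\eta(\xi)\big).
\]

\emph{Step 2: the cutoff at $t/2$.} Let $\xi\ge0$ and $Y=1+\sigma\xi$. Consider
the histories with $m\ge1$ which end at $(0,\xi)$, with no restriction on the
times. Let $s'$ be the time of the last positive kick ($s'=0$ if there is none),
and let $Z=X+\sum_{k_j>0}k_js_j-s'$. Then $Z$ bounds $|\xi-s'|$ and all the other
times. We claim that
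\begin{equation}\label{E0}
\e^{\gamma\xi}\sum|\text{weight}|\;Z\,(X+q)^4\le C\sigma^3Y^{-2-\alpha}.
\end{equation}
If $q=0$, then $n_0=1$ and there is a single kick, of charge $-1$. The total is
$O(\sigma^4\e^{-c\xi})$. If $q\ge1$, then $S'=1+\sigma s'\ge Y/(X+q)$, so the last
positive kick gives a factor $\lesssim\sigma Y^{-2-\alpha}$. For $q=1$ we have
$Z=X$, and the seed gives $\sigma^2$. For $q\ge2$ the seed gives $\sigma^3$, and
$Z\lesssim\sigma^{-1}\prod S_j$. The product runs over the positive kicks, and it
includes the last one only if its charge is at least $2$. These factors are
harmless, since $S^{-1-\alpha}$ is integrable and $b_2\ge b_1+1$. This proves
\eqref{E0}.

Let $\K(\xi)=\K(\infty,\xi)$. If $\xi<s$, a history with a kick after $s$ has
$Z\ge s-\xi$. If $\xi>s$, a history with all its times below $s$ has
$Z\ge\xi-s$ and $X+q\ge Y/S$. So \eqref{E0} gives
$|\K(\xi)|\le C\sigma^2\e^{-\gamma\xi}Y^{-1-\alpha}$ and
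\[
\big|\K(s,\xi)-\mathbf 1_{\xi<s}\K(\xi)\big|\le
C\sigma^2\e^{-\gamma\xi}\,\frac{Y^{-1-\alpha}}{1+|\xi-s|}\,\min(1,S/Y)^4 .
\]
For $s=t-\xi$ we have $S^{-\beta}\min(1,S/Y)^4\le CT^{-\beta}$. Also
$\int_0^tY^{-1-\alpha}(1+|t-2\xi|)^{-1}d\xi\le CT^{-1}|\log\sigma|$. Hence, up to
the allowed error,
\begin{equation}\label{half}
N_1(t)=\int_0^{t/2}\K(\xi)\,\zeta_1(t-\xi)\,d\xi .
\end{equation}

\emph{Step 3: the form of $\K$.} By \eqref{E0}, the histories with $Z\ge\xi/2$
contribute $O(\sigma^3\e^{-\gamma\xi}Y^{-2-\alpha})$ to $\K(\xi)$. The others are
exactly those obtained by adding the kick $(1,\xi-y)$ to a history which ends at
some $(-1,y)$ and has $Z=X+\sum_{k_j>0}k_js_j<\xi/2$. Let $d\mathfrak w$ denote
the weight of the histories which end with $n=-1$, integrated also in $\xi_0$. As
in Step 2, $\int Z\e^{\gamma y}\,d|\mathfrak w|\le C\sigma^2$. The main part of
$\K(\xi)$ is therefore
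\[
w_1^2\,\xi^2\int_{Z<\xi/2}\zeta_1(\xi-y)\,d\mathfrak w .
\]
We insert \eqref{form}, we use
$|U(\sigma\xi-\sigma y)-U(\sigma\xi)|\le C\sigma ZY^{-b}$, and we remove the
restriction on $Z$. With $H=\int\e^{-Py}d\mathfrak w$, this gives
\begin{equation}\label{Kform}
\begin{gathered}
\K=\K^++\overline{\K^+}+\K^r,\qquad
\K^+(\xi)=w_1^2\,\eps A_*H\,\xi^2\e^{P\xi}U(\sigma\xi),\\
|\K^r(\xi)|\le C\sigma^3\e^{-\gamma\xi}Y^{-1-2\alpha-\delta}.
\end{gathered}
\end{equation}
Up to $O(\sigma^3)$, only two kinds of histories contribute to $H$: those with
$n_0=-1$ and no kick, and those with $n_0=0$ and one kick of charge $-1$. Since
$\tilde g$ and $\tilde\eta$ are even,
\[
H=\eps\Lap[\tilde g](p_0)+\eps\Lap[\tilde g](-p_0)
+\Lap[\zeta^{\rm lin}](-p_0)\big(D_1(p_0)-D_1(-p_0)\big)+O(\sigma^3).
\]
Now $D_1\Lap[\zeta^{\rm lin}]=\eps\Lap[\tilde g]$ and $D_1(p_0)=0$, so
$H=\eps AD_1'(p_0)(1+O(\sigma))$.

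\emph{Step 4: conclusion.} We insert \eqref{form} and \eqref{Kform} in
\eqref{half}. The remainder in \eqref{form} gives
$O(\sigma^4\e^{-\gamma t}T^{-b})$. What is left is twice the real part of
\[
\eps A_*\e^{Pt}\int_0^{t/2}\K(\xi)\,\e^{-P\xi}\,U(\sigma t-\sigma\xi)\,d\xi .
\]
The term $\K^+$ gives exactly $N^+_{\kappa',0}$, with
\[
\kappa'=\frac{w_1^2\,\eps A_*^2H}{\sigma^4A\,D_1'(p_0)}=\frac{A^2}{|A|^2}+O(\sigma).
\]
By \eqref{U}, the integral containing $\K^r$ equals
$U(\sigma t)\int_0^\infty\K^r\e^{-P\xi}d\xi+O(\sigma^2T^{-b})$, and the
coefficient of $U(\sigma t)$ is $O(\sigma^2)$.

Finally, $\overline{\K^+}\e^{-P\xi}=\e^{-2\imm\xi\Im P}k(\xi)$, where $k(0)=0$,
$|k|\le C\sigma^2Y^{-1-\alpha}$ and $|k'|\le C\sigma^3Y^{-1-2\alpha-\delta}$. We
integrate by parts. The term with $k'$ is treated like $\K^r$, while the term with
$U'$ and the boundary term are $O(\sigma^2T^{-b})$. The two multiples of
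$U(\sigma t)$ so obtained define $\lambda_1'=O(\sigma)$.
\end{proof}

\subsection{The forward result}
\begin{Theorem}\label{MAIN}
Assume {\rm(H1)--(H3)}. For every small enough $\eps>0$ there are $C_\eps\ne0$ and
\[
P_\eps=p_0+\Lambda\,(\eps^2w_1^2A^2)^{1/4}+O(\eps^{3/4})
\]
such that the solution of \eqref{V} with datum \eqref{datum} satisfies
\eqref{law}. Its limit velocity distribution $\eta_\infty$ satisfies, for some
$C'_\eps\ne0$ and as $\xi\to+\infty$,
\begin{equation}\label{final}
\tilde\eta_\infty(\xi)=\xi^{1-\beta}\Big(\Re\big(C_\eps'\e^{P_\eps\xi}\big)
+O\big(\xi^{-\delta}\e^{\xi\Re P_\eps}\big)\Big).
\end{equation}
The numbers $\beta,\Lambda,\delta,\theta_0$ are universal, while the constants in
the remainders of \eqref{law} and \eqref{final} depend on $\eps$. If $p_0$ is
real, so are $P_\eps$, $C_\eps$ and $C'_\eps$.
\end{Theorem}

\begin{proof}
We use the Schauder-Tychonoff theorem. Let $\mathcal C$ be the set of
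$(\kappa,\lambda_1,r,(z_k)_{k\ge2})$ such that
\[
\big|\kappa-A^2/|A|^2\big|\le\sigma^{1/4},\qquad|\lambda_1|\le\sigma^{1/4},\qquad
\|r\|_{\mathcal Y}\le\sigma^{1/4},
\]
and the $z_k$ are real continuous functions with $|z_k|\le1$. It is convex, and it
is closed for the locally uniform convergence of each component.

\emph{The field.} Given a point of $\mathcal C$, let $(U,\lambda)$ be as in
Theorem \ref{stab}. Put $P=p_0+\sigma(\lambda+\lambda_1)$ and $\gamma=-\Re P$, so
that $\gamma\le\gamma_0-\sigma$. Put also $N^+=N^+_{\kappa,\lambda_1}$ and
\[
R(t)=\eps\sigma A\,D_1'(p_0)\,\e^{Pt}(ur)(\sigma t).
\]
We define $\zeta_k=\sigma^{1/2}E_kz_k$ for $k\ge2$, and
\begin{multline}\label{z1}
\zeta_1=\zeta^{\rm lin}+2\Re\Big(\eps A\big(\e^{Pt}U(\sigma t)-\e^{p_0t}\big)
+\frac{\e^{\bar p_0t}*N^+}{D_1'(\bar p_0)}\Big)\\
+(2\Re N^++\Re R)+\Gamma_1*(2\Re N^++\Re R).
\end{multline}
By \eqref{pert},
$\eps A(\e^{Pt}U(\sigma t)-\e^{p_0t})=\e^{p_0t}*(N^++R)/D_1'(p_0)$. This shows
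that $|\zeta_1-\zeta^{\rm lin}|\le C\eps\sigma$. Together with \eqref{res}, it
also shows that
\begin{equation}\label{ifreal}
\zeta_1+K_1*\zeta_1=\eps\tilde g+2\Re N^++R\qquad\text{whenever $R$ is real.}
\end{equation}

Let us check \eqref{form}. The function $V=\kappa J[U]+\lambda_1U$ satisfies
$V=(\lambda+\lambda_1)U+O(\jt t^{-b})$ by \eqref{pert}. Differentiating $J[U]$ we
also get $V'=O(\jt t^{-b})$. Hence the second line of \eqref{z1} has the form
\eqref{form}, with $A_*$ replaced by a constant of size $O(\sigma)$. Next, with
$\Omega=P-\bar p_0$,
\[
\Omega\int_0^t\e^{-\Omega s}V(\sigma t-\sigma s)\,ds
=V(\sigma t)-\e^{-\Omega t}V(0)
-\sigma\int_0^t\e^{-\Omega s}V'(\sigma t-\sigma s)\,ds .
\]
Since $\Re\Omega\ge\sigma$, the last two terms are $O(T^{-b})$. Since $|\Omega|$
is bounded below, $\e^{\bar p_0t}*N^+$ has the same form as the second line. So
\eqref{form} and \eqref{boot} hold.

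\emph{The map.} Let $\kappa',\lambda_1'$ be given by Proposition \ref{first}.
Define $r'$ by
\[
\eps\sigma A\,D_1'(p_0)\,\e^{Pt}(ur')(\sigma t)=N_1-2\Re N^+_{\kappa',\lambda_1'},
\]
and let $\sigma^{1/2}E_nz_n'$ be the solution of $\zeta+K_n*\zeta=N_n$.
Propositions \ref{high} and \ref{first} give
$\|r'\|_{\mathcal Y}+|z_n'|\le C\sigma^{1/2}$. So for small $\sigma$ we have
defined a map from $\mathcal C$ into itself.

The map is continuous by Theorem \ref{stab} and dominated convergence, since our
bounds on the normalized weights are uniform on $\mathcal C$. Moreover
$\hat h_n(t,nt)=\frac1{2\pi}\int\e^{-\imm nx(t)}f(0,x,v)\,dx\,dv$, where $x(t)$ is
the characteristic of a uniformly bounded force. These functions are locally
equicontinuous in $t$. Hence so are $N_n$, $r'$ and $z_n'$, and the image of the
map is relatively compact. There is therefore a fixed point.

At a fixed point $R=N_1-2\Re N^+$ is real. By \eqref{ifreal}, all the equations
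\eqref{volt} hold. So the datum transported by the force \eqref{force} is a smooth
solution of \eqref{V}, and by uniqueness it is the solution of the Cauchy problem.
Its force is $2w_1\zeta_1(t)\sin x+O(\e^{-2\gamma t})$, and \eqref{law} follows
from \eqref{form} and \eqref{U}, with $P_\eps=P$. The formula for $P_\eps$ follows
from Theorem \ref{stab}, because $\kappa=A^2/|A|^2+O(\sigma)$,
$\lambda_1=O(\sigma)$ and $\|r\|=O(\sigma^{1/2})$. Finally
$\tilde\eta_\infty(\xi)=\tilde\eta(\xi)-\K(\xi)/(w_1\xi)$, so \eqref{Kform} gives
\eqref{final}.
\end{proof}

\section{Linear vs nonlinear}
We now verify the hypotheses for the standard datum.

\begin{Theorem}\label{maxw}
Consider the Vlasov-Poisson or the Vlasov-HMF equation with the datum
\eqref{cos}. There are $0<w_-<w_+$ such that the conclusions of Theorem
\ref{MAIN} hold for every $w\in(-1,0)\cup(0,w_-)\cup(w_+,\infty)$.
\end{Theorem}

\begin{proof}
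Here $\eta=g=M$, and (H1) holds for every $\gamma_2$. Let
$Z(p)=\int_0^\infty\xi\e^{-p\xi-\xi^2/2}d\xi$. It tends to $0$ at infinity in
every half-plane $\Re p\ge-C$. So for (H2) it is enough to consider the zeros in
$\Re p\ge-\gamma_0$. From $Z=1-p\Lap[\tilde M]$ and $Z'=pZ-\Lap[\tilde M]$ we get
\begin{equation}\label{resid}
wA=-\frac{1+w}{1+w+p_0^2}.
\end{equation}

\emph{Attractive case.} On $\R$, $Z$ decreases strictly from $+\infty$ to $0$, and
$Z(0)=1$. For non-real $p$ we have $|Z(p)|<Z(\Re p)$. Hence the root $p_0<0$ of
$Z=1/|w|$ is simple, and it is the only zero of any $D_n$ in $\Re p\ge p_0$. The
number $A$ is real and nonzero.

\emph{Long waves.} This is Landau's computation. For $\Re p>0$ we have
$Z(p)=\int v^2M(v)(p^2+v^2)^{-1}dv$, and
$\Im Z(\imm y)=-\sqrt{\pi/2}\,y\,\e^{-y^2/2}$. So $Z$ avoids $(-\infty,0]$ in
$\Re p\ge0$. Also $Z=p^{-2}-3p^{-4}+O(p^{-6})$ at infinity in $\Re p\ge-1$.

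By Rouch\'e's theorem there is $c_0>0$ such that, for any $w'>0$, the function
$1+w'Z$ has at most one pair of zeros in $\Re p\ge-c_0$. They are simple, they
occur only for large $w'$, and they do occur for $w'$ large enough. They satisfy
$p^2=-w'-3+O(1/w')$. One Newton step from the imaginary axis gives
$-\Re p\asymp w'^2\e^{-w'/2}$. Since $w_n\le w/4$ for $n\ge2$, (H2) holds for
large $w$. By \eqref{resid}, $A\to1/2$.

\emph{Short waves.} We have $Z(p)=Z(-p)-\sqrt{2\pi}\,p\,\e^{p^2/2}$, with
$|Z(-p)|\le1$ for $\Re p\le0$. Let $x_0>0$ solve
$\sqrt{2\pi}\,x_0\e^{x_0^2/2}=1/w$, so that $x_0\to\infty$ as $w\to0$. Consider
the half-plane $\Re p\ge-x_0-1/x_0$. There $|Z|\le(\e+o(1))/w<4/w$, so $D_n$ has
no zeros for $n\ge2$. The zeros of $D_1$ there have bounded imaginary part, and
they solve
\[
\log(-p)+\frac{p^2}2=\log x_0+\frac{x_0^2}2+\imm\pi l+O(w),\qquad l\text{ odd}.
\]
They are simple, with $-\Re p=x_0+\frac{\pi^2l^2}{2x_0^3}(1+o(1))$. Thus (H2)
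holds, with $p_0,\bar p_0$ corresponding to $l=\pm1$. Since $p_0^2=x_0^2+O(1)$,
\eqref{resid} gives $\arg A^2\to0$.
\end{proof}

The linear and the nonlinear field agree to leading order for
$t\ll\eps^{-1/2}$. After that time the echoes change the law, however small $\eps$
is. The nonlinear field is eventually larger than the linear one, because
$\Re P_\eps>\Re p_0$, and its algebraic factor does not disappear as $\eps\to0$.
When the change takes place, the field is already exponentially small in
$\eps^{-1/2}$. So there is no conflict with the observation of Landau's rate in
small amplitude simulations.

The result also bears on the comparison made in \cite{BCR}. The datum \eqref{cos}
is entire, while by \eqref{final} the limit state is analytic in a strip of
half-width exactly $-\Re P_\eps$, the decay rate of the field. In the forward
problem, then, the echoes do lower the exponential rate and do produce an
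algebraic correction. Both effects belong to the solution, and not only to the
norms used to estimate it.

\begin{Remark}
Multiplying by a Maxwellian in the transverse velocities, Theorem \ref{maxw} gives
the same law for a plane cosine wave on a torus of any dimension.
\end{Remark}

\begin{Remark}
If $p_0$ is not real, the real linear map $g\mapsto A$ is onto $\C$. So whenever
$\eta$ satisfies (H1) and (H2), Theorem \ref{MAIN} applies to an open cone of
profiles $g$. For $g=M$ and $w\in[w_-,w_+]$ our argument gives no conclusion, and
the constants $\theta_0$, $w_\pm$ are not explicit. What is missing is the analog
of Theorem \ref{limit} and Lemma \ref{iso} on all the rays $|\arg t|<\pi/4$.
\end{Remark}

\section*{Appendix: proof of Lemma \ref{initial}}
Write $a(t)=\sum_na_nt^{4n}/(4n)!$. Then $a_0=1$, and \eqref{model} gives
\[
a_{n+1}=2^{-4n-3}\sum_{i+j=n}(4i+1)(4i+2)\,a_ia_j\sum_{l=0}^{4j}\binom{4n+3}l .
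\]
Put $\tau=(t/10)^4\le1$ and $x_n=10^{4n}a_n/(4n)!$, so that $a=\sum x_n\tau^n$.
The first coefficients are rational numbers with the following rounded values.
\[
\begin{array}{c|ccccccc}
n&1&2&3&4&5&6&7\\\hline
a_n&0.25&0.44531&1.3956&5.7079&27.397&146.29&842.9\\
x_n&104.17&1104.4&2913.5&2728.1&1126.1&235.78&27.65
\end{array}
\]
Pairing the terms $(i,j)$ and $(j,i)$ in \eqref{model}, we get
$a_{n+1}\le\sum_{i\le n/2}(4i+1)(4i+2)a_ia_{n-i}$. For $n\ge7$ and $1\le i\le n/2$
we have $(4i+1)(4i+2)\le6\binom ni$. By induction, $a_n\le n!/4$ for all $n\ge1$.
Hence $a$ is entire, and
\[
\sum_{n\ge8}x_n\le4.1,\qquad\sum_{n\ge8}nx_n\le33,\qquad\sum_{n\ge8}n^2x_n\le267 .
\]
These bounds give $a(2.6)<1.5$, $a(10)<8245$, and all the claims of the lemma on
$a$ and $p$.

It remains to estimate $Q$. We have
\[
Qa^2=\sum_{i,j}\big(8(i-j)^2-2(i+j)\big)x_ix_j\tau^{i+j}.
\]
Keep only the pairs with $i,j\le7$, and denote by $c_n$ and $Q_nc_n$ the resulting
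coefficients of $\tau^n$ in $a^2$ and $Qa^2$. Their rounded values are
\[
\begin{array}{c|cc||c|cc||c|cc}
n&c_n&Q_n&n&c_n&Q_n&n&c_n&Q_n\\\hline
0&1&0&5&7.006\cdot10^6&3.253&10&2.716\cdot10^6&2.75\\
1&208.33&6&6&1.475\cdot10^7&3.119&11&6.82\cdot10^5&0.16\\
2&1.306\cdot10^4&1.412&7&1.843\cdot10^7&3.149&12&1.18\cdot10^5&-7.09\\
3&2.359\cdot10^5&3.581&8&1.453\cdot10^7&3.152&13&1.30\cdot10^4&-18\\
4&1.832\cdot10^6&2.982&9&7.579\cdot10^6&3.149&14&764&-28
\end{array}
\]

Consider $(Q-8/3)a^2$. The omitted pairs with $\min(i,j)\le6$ give positive terms.
The other omitted pairs, together with the terms $n\ge11$, give at least
$-3.2\cdot10^6\tau^{11}$. This is dominated by the term $n=7$, which exceeds
$8\cdot10^6\tau^7$. Therefore
\[
(Q-8/3)\,a^2\ge-\tfrac83+694\,\tau-16400\,\tau^2+215000\,\tau^3 .
\]
This cubic is increasing, and it is positive at $\tau=0.26^4$. So $Q>8/3$ on
$[2.6,10]$. The same domination gives $Qa^2\ge Q_1c_1\tau=t^4/8$ on $(0,10]$.
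Hence $Q>0$ there, and $Q\ge t^4/18$ on $(0,2.6]$.

Finally consider $(4-Q)a^2$. The terms $n\le2$ add up to at least
$4-417\tau+33700\tau^2>0$, and the terms $n\ge3$ are positive. The omitted pairs
give at least $-16\cdot8245\cdot267\,\tau^8>-3.6\cdot10^7\tau^8$, while the terms
$n=6,7,8$ give at least $4\cdot10^7\tau^8$. Hence $Q<4$ on $(0,10]$.\qed

\begin{thebibliography}{IPWW}
\bibitem[B]{B} J. Bedrossian, \emph{Nonlinear echoes and Landau damping with
insufficient regularity}, Tunis. J. Math. 3 (2021).
\bibitem[BMM]{BMM} J. Bedrossian, N. Masmoudi, C. Mouhot, \emph{Landau damping:
paraproducts and Gevrey regularity}, Ann. PDE 2 (2016).
\bibitem[BCR]{BCR} D. Benedetto, E. Caglioti, S. Rossi, \emph{Comparison between
the Cauchy problem and the scattering problem for the Landau damping in the
Vlasov-HMF equation}, arXiv preprint (2021).
\bibitem[BBP]{BBP} H. L. Berk, B. N. Breizman, M. Pekker, \emph{Nonlinear dynamics
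of a driven mode near marginal stability}, Phys. Rev. Lett. 76 (1996).
\bibitem[BM]{BM} J. Bernier, M. Mehrenberger, \emph{Long-time behavior of second
order linearized Vlasov-Poisson equations near a homogeneous equilibrium},
arXiv:1903.08374.
\bibitem[BCP]{BCP} M. Brunetti, F. Califano, F. Pegoraro, \emph{Asymptotic
evolution of nonlinear Landau damping}, Phys. Rev. E 62 (2000).
\bibitem[CM]{CM} E. Caglioti, C. Maffei, \emph{Time asymptotics for solutions of
Vlasov-Poisson equation in a circle}, J. Stat. Phys. 92 (1998).
\bibitem[D]{D} P. Degond, \emph{Spectral theory of the linearized Vlasov-Poisson
equation}, Trans. Amer. Math. Soc. 294 (1986).
\bibitem[EF]{EF} J. Eggers, M. A. Fontelos, \emph{Anomalous dimensions of the
Smoluchowski coagulation equation}, arXiv:2212.12714.
\bibitem[FR]{FR} E. Faou, F. Rousset, \emph{Landau damping in Sobolev spaces for
the Vlasov-HMF model}, Arch. Ration. Mech. Anal. 219 (2016).
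\bibitem[GNR]{GNR} E. Grenier, T. Nguyen, I. Rodnianski, \emph{Landau damping for
analytic and Gevrey data}, Math. Res. Lett. 28 (2021).
\bibitem[H]{H} F. J. Hickernell, \emph{Time-dependent critical layers in shear
flows on the beta-plane}, J. Fluid Mech. 142 (1984).
\bibitem[HV]{HV} H. J. Hwang, J. J. L. Vel\'azquez, \emph{On the existence of
exponentially decreasing solutions of the nonlinear Landau damping problem},
Indiana Univ. Math. J. 58 (2009).
\bibitem[IPWW]{IPWW} A. Ionescu, B. Pausader, X. Wang, K. Widmayer,
\emph{Nonlinear Landau damping and wave operators in sharp Gevrey spaces},
arXiv:2405.04473.
\bibitem[K]{K} M. G. Krein, \emph{Integral equations on a half-line with kernel
depending upon the difference of the arguments}, Amer. Math. Soc. Transl. (2) 22
(1962).
\bibitem[L]{L} L. Landau, \emph{On the vibrations of the electronic plasma},
J. Phys. USSR 10 (1946).
\bibitem[Lu]{Lu} Y. Luo, \emph{Infinitely many plasma echo cascades and Sobolev
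norm divergence at the Gevrey-3 threshold}, arXiv:2611.25540.
\bibitem[MV]{MV} C. Mouhot, C. Villani, \emph{On Landau damping}, Acta Math. 207
(2011).
\bibitem[O]{O} T. O'Neil, \emph{Collisionless damping of nonlinear plasma
oscillations}, Phys. Fluids 8 (1965).
\end{thebibliography}
\end{document}
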